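\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\prob}{\mathbb{P}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\bfd}{\boldsymbol{d}}
\newcommand{\bfk}{\boldsymbol{k}}
\newcommand{\CMnd}{{\rm CM}_n(\boldsymbol{d})}
\newcommand{\dmax}{d_{\max}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\setenumerate{label={\normalfont{(\roman*)}}}
\numberwithin{equation}{section}

\title{Repairing the configuration model:\\ exactly uniform graphs with given degrees in linear time}
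\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The uniform simple graph with prescribed degrees is the benchmark against which clustering and other network statistics are judged. For degrees of infinite variance the configuration model is almost never simple, and erasing its multiple edges biases these statistics. We give an algorithm that repairs the configuration model instead. Its output is exactly uniform, and its expected running time is linear in the number of edges whenever the $\dmax$ largest degrees carry at most one percent of the total degree. This covers power laws with every exponent $\tau>2$, where linear time was known only for $\tau>2.88$. A second version handles all dense degree sequences that are tame in the sense of Barvinok and Hartigan. Together they generate a uniform $d$-regular graph on $n$ vertices in expected time $O(nd)$, for every $d$. The algorithm also couples the uniform graph to the erased configuration model with the smallest possible order of differing edges.
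\end{abstract}

\section{Introduction}\label{sec:intro}

Many observed networks have power-law degrees with exponent $\tau\in(2,3)$ and contain many triangles. Part of this clustering is a consequence of the degrees alone. To find out how large that part is, one compares the network with a \emph{null model}, ideally a graph drawn uniformly from all simple graphs with the same degrees. The configuration model yields such a graph when it happens to be simple, but for $\tau<3$ this event has vanishing probability. It is therefore common to erase the self-loops and merge the multiple edges~\cite{BDM}.

Van der Hofstad, van Leeuwaarden and Stegehuis~\cite{HLS} determined the local clustering coefficient $c(k)$ of vertices of degree $k$ in this erased configuration model. They found that the degrees alone make $c(k)$ decay as a power of $k$ beyond $\sqrt n$, a feature usually read as evidence of hierarchy. Gao, van der Hofstad, Southwell and Stegehuis~\cite{GHSS} obtained the same shape for the uniform graph, but with the constant $-\Gamma(2-\tau)$ of~\cite{HLS} replaced by $\pi/\sin(\pi\tau)$. Erasing thus biases clustering at leading order. A valid comparison needs samples from the uniform graph itself, and for large networks it needs them fast.

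Exact samplers have been studied for a long time. McKay and Wormald~\cite{MW} removed the multiple edges of the configuration model by switchings, for $\dmax^4=O(L)$, where $L$ is the total degree. Gao and Wormald extended this to $d$-regular graphs with $d=o(\sqrt n)$~\cite{GWreg}, and to power laws with $\tau>(21+\sqrt{61})/10\approx2.881$~\cite{GWpl}. Arman, Gao and Wormald~\cite{AGW} reduced the expected running times in these three settings to $O(L)$, $O(nd+d^4)$ and $O(n)$. To our knowledge these are the best bounds known. Sequential algorithms~\cite{SW,KV,BKS} are fast, but are only approximately uniform and require $\dmax=o(\sqrt n)$ or less. Markov chains~\cite{JS,CDG,GG} apply much more widely. Recent preprints prove polynomial mixing of the switch chain for all bipartite degree sequences~\c{}\cite{FQW} and for all degree sequences~\cite{OAI}. The latter also gives an exact sampler with polynomial expected running time, but its mixing bound is $2n^8$.

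In this paper we sample exactly and in linear expected time for every $\tau>2$, and for regular graphs of every degree. The algorithms of~\cite{MW,GWreg,GWpl,AGW} start over whenever a switching is rejected, so they need the \emph{total} rejection probability to stay away from one. We show that a rejection can be arranged to reveal only a bounded number of edges and non-edges, and to leave the rest of the graph exactly uniform. The revealed pairs are then rerandomized by further switchings. It now suffices that a \emph{single} switching is rejected with small constant probability.

Section~\ref{sec:basic} introduces the models and the invariant that our algorithms maintain. Section~\ref{sec:main} states the results and derives the two sampling theorems from Propositions~\ref{prop:sparse} and~\ref{prop:dense}. Section~\ref{sec:prelim} contains the mechanism common to both propositions, which are proved in Sections~\ref{sec:sparse} and~\ref{sec:dense}.

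\section{Basic notions}\label{sec:basic}

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$ and $t_+=\max(t,0)$, and $u\sim v$ when $uv$ is an edge. Running times refer to a random access machine with words of logarithmic length, on which arithmetic and drawing a random word take unit time. A coin whose bias is a ratio of integers of $O(1)$ words can then be flipped exactly in expected time $O(1)$.

\paragraph{Degree sequences.}
Throughout, $\bfd=(d_1,\dots,d_n)$ is a sequence of positive integers with even sum, ordered so that $\dmax=d_1\geq\dots\geq d_n$. It is \emph{graphical} if some simple graph has these degrees. We put
\begin{equation}
L=\sum_{i\in[n]}d_i,\qquad J=\sum_{i\leq\min(\dmax,n)}d_i .
\end{equation}
Thus $J$ bounds the total degree of the neighbors of any vertex. The condition $J=o(L)$ is the one under which Gao and Ohapkin~\cite{GO} estimated edge probabilities. Following Barvinok and Hartigan~\cite{BH}, we call $\bfd$ \emph{$\gamma$-tame} if there are weights $w_1,\dots,w_n>0$ such that
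\begin{equation}\label{eq:pij}
p_{ij}=\frac{w_iw_j}{1+w_iw_j}
\end{equation}
lies in $[\gamma,1-\gamma]$ for all $i\neq j$, and $\sum_{j\neq i}p_{ij}=d_i$ for all $i$.

\paragraph{The configuration model.}
The multigraph $\CMnd$ is obtained by giving vertex $i$ a set of $d_i$ half-edges and choosing a uniform perfect matching of all $L$ half-edges. Given that it is simple, it is uniform. The \emph{erased configuration model} keeps one edge between each two distinct adjacent vertices. We let $Z$ be the number of edges that this removes.

\paragraph{States and exact steps.}
A \emph{pin} is a pair of distinct vertices together with a value, $1$ for an edge or $0$ for a non-edge. A \emph{state} $S=(\bfk,F)$ consists of a degree sequence $\bfk$ on a finite vertex set and a set $F$ of pins. Let $\Omega(S)$ be the set of simple graphs with degrees $\bfk$ that agree with all pins. A pair of distinct vertices without a pin is \emph{free}. The number $r_y$ of free edges at a vertex $y$ is the same for all graphs in $\Omega(S)$.

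Our algorithms hold a state $S$ and a graph $G\in\Omega(S)$. A \emph{step} is a random map $(S,G)\mapsto(S',G')$ with $G'\in\Omega(S')$. We call it \emph{exact} if, for every $S'$,
\begin{equation}\label{eq:exact}
\sum_{G\in\Omega(S)}\prob\big((S,G)\mapsto(S',G')\big)\quad\text{is the same for all }G'\in\Omega(S').
\end{equation}
Suppose that the first graph is uniform given the first state. Suppose also that all steps are exact, and that the choice of the next step and the decision to stop depend only on the states visited so far. By induction on the number of steps,
\begin{equation}\label{eq:inv}
\text{given all states visited so far, the current graph is uniform on }\Omega(S).
\end{equation}
In particular, a run that stops in the state $(\bfd,\varnothing)$ returns a uniform graph with degrees $\bfd$. Runs that stop elsewhere can be discarded without causing bias.

\section{Main results}\label{sec:main}

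Our first theorem allows hubs of degree far above $\sqrt L$.

\begin{theorem}[Heavy-tailed degrees]\label{thm:sparse}
There is an algorithm that, given a graphical sequence $\bfd$ with $J\leq L/100$, outputs an exactly uniform simple graph with degrees $\bfd$ in expected time $O(L)$.
\end{theorem}

Writing down the graph already takes time of order $L$, so the bound is optimal. For large $L$, the proof also shows that $J\leq L/100$ implies that $\bfd$ is graphical.

\begin{corollary}[Scale-free degrees]\label{cor:pl}
Let the degrees be i.i.d.\ copies of a positive integer variable $D$ with finite mean, with one degree raised by one if the sum is odd. Almost surely, for all large $n$, a uniform graph with these degrees is generated in expected time $O(n)$. This includes $\prob(D=k)\sim Ck^{-\tau}$ for every $\tau>2$.
\end{corollary}

Indeed, almost surely $L/n\to\expec[D]$ and $\dmax=o(n)$. Since $J\leq K\dmax+\sum_id_i\ind{d_i>K}$ for every $K$, the strong law of large numbers gives $J=o(L)$.

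In dense graphs a fixed fraction of all switchings is invalid, and a different construction is needed.

\begin{theorem}[Dense degrees]\label{thm:dense}
For every $\gamma>0$ there is an algorithm that, given a graphical $\gamma$-tame sequence $\bfd$, outputs an exactly uniform simple graph with degrees $\bfd$ in expected time $O_\gamma(n^2)$.
\end{theorem}

\begin{corollary}[Regular graphs]\label{cor:reg}
For all $1\leq d<n$ with $nd$ even, an exactly uniform $d$-regular graph on $n$ vertices can be generated in expected time $O(nd)$, with an absolute implied constant.
\end{corollary}

Here Theorem~\ref{thm:sparse} applies to the graph when $d\leq n/100$, and to its complement when $n-1-d\leq n/100$. In the remaining cases the sequence is $\frac1{100}$-tame.

The algorithm of Theorem~\ref{thm:sparse} starts from the configuration model and changes little of it. This shows how far the erased model is from the uniform graph.

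\begin{theorem}[Distance to the erased model]\label{thm:coupling}
There is an absolute constant $C$ such that, for graphical $\bfd$ with $J\leq L/100$, the uniform graph can be coupled to $\CMnd$ so that the expected number of its edges missing from the erased configuration model is at most $C\,\expec[Z]$. For i.i.d.\ power-law degrees with $\tau\in(2,3)$, the two graphs then differ in $O_{\prob}(n^{3-\tau}\log n)$ edges.
\end{theorem}

In any coupling at least $Z$ edges are missing, so the first bound is sharp up to the constant. Janson~\cite{Jan} showed that, for degrees with bounded second moment, switching away the self-loops and multiple edges gives an asymptotically uniform graph. Theorem~\ref{thm:coupling} needs no second moment.

\paragraph{Testing for clustering.}
Under the null hypothesis, an observed network and independent outputs of our algorithm are exchangeable. The rank of the observed value of $c(k)$, or of any other statistic, therefore gives an exact test at finite $n$. No assumption on a mixing time is involved.

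\paragraph{Related techniques.}
The invariant~\eqref{eq:inv} is that of the randomness recycler of Fill and Huber~\cite{FH}. Feng, Guo and Yin~\cite{FGY} combined a similar invariant with a correcting filter to sample spin systems. Those methods resample a few variables given their neighbors, which the degree constraints prevent here. The two rejections in Section~\ref{sec:release} are the forward and backward rejections of~\cite{MW}, and the loop that implements the second is a two-coin Bernoulli factory as in~\cite{GLR}. Section~\ref{sec:sparse} uses the three-edge switching of~\cite{GHSS,GO}, and the estimator of~\cite{KLM} for the size of a union. The chain in Section~\ref{sec:dense} walks among graphs with almost the right degrees, as in~\cite{JS}. The new ingredient is a representation of the number of available switchings that keeps both rejections local.

\paragraph{Scope.}
We have not optimized the constant $1/100$, and the constant in Theorem~\ref{thm:dense} is far too large for practical use. We do not obtain linear time for every graphical sequence. In particular, power laws with $\tau\leq2$ are not covered in general.

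\subsection{Overview of the proof}\label{sec:overview}

Both algorithms start from degrees for which a uniform graph is easy to draw, and then change the degrees one or two units at a time. A change may require pinning a few pairs, so everything rests on being able to get rid of pins. To \emph{clear} a state $(\bfk,F)$ is to apply exact steps, chosen and stopped on the basis of the states alone, until we either reach $(\bfk,\varnothing)$ or \emph{abort}.

Call $\bfk$ an \emph{intermediate sequence} if it arises from $\bfd$ by detaching some half-edges, never the last one of a vertex, and making each of them a new vertex of degree one. We refer to these new vertices as \emph{leaves}.

\begin{proposition}[Clearing, heavy-tailed degrees]\label{prop:sparse}
Let $J\leq L/100$, let $L$ be sufficiently large and let $\bfk$ be an intermediate sequence.
\begin{enumerate}
\item Every state $(\bfk,F)$ with $|F|\leq2$ can be cleared so that, for every initial graph, the expected time and the expected number of changed edges are $O(1)$, and the probability of aborting is $O(L^{-3})$.
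\item If $|F|\leq1$, a free pair $uv$ is an edge of a uniform graph in $\Omega(\bfk,F)$ with probability at most $2r_ur_v/L$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Clearing, dense degrees]\label{prop:dense}
For every rational $\beta\in(0,\frac12)$ there is $\delta>0$ with the following property. Let the weights $w_i$ take values in a fixed finite set of positive rationals, and let $p_{ij}$ in~\eqref{eq:pij} lie in $[\beta,1-\beta]$ for all $i,j\in[n]$, including $i=j$. Let $n$ be sufficiently large, and suppose that
\begin{equation}\label{eq:tol}
\Big|k_i-\sum_{j\in[n]}p_{ij}\Big|\leq\delta n\qquad\text{for all }i\in[n].
\end{equation}
\begin{enumerate}
\item Every state $(\bfk,F)$ with $|F|\leq2$ can be cleared so that, for every initial graph, the expected time is $O(1)$ and the probability of aborting is $O(n^{-3})$.
\item In a uniform graph with degrees $\bfk$, every pair takes each of the values $0$ and $1$ with probability at least $\beta/2$.
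\end{enumerate}
\end{proposition}

We now deduce the two sampling theorems. For bounded $L$ we redraw the configuration model until it is simple, so we may assume that $L$ is large.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
A run starts by detaching all but one half-edge from every vertex, and drawing a uniform perfect matching on the resulting $L$ vertices of degree one. We then return the leaves one at a time, in a fixed order. To return the leaf $\lambda$ to its vertex $u$, in a state without pins, we look at the neighbor $x$ of $\lambda$.
\begin{enumerate}
\item If $x\neq u$ and $x\not\sim u$, we delete $\lambda$ and add the edge $ux$.
\item Otherwise there is a \emph{conflict}. We pin the edge $\lambda x$, and also the edge $ux$ if $x\neq u$. We then clear the state and try again.
\end{enumerate}
The step that either returns the leaf or places the pins is exact. In (i), each graph with the new degrees arises from exactly $k_u+1$ graphs. In (ii), each graph that agrees with the new pins arises once.

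By~\eqref{eq:inv} and Proposition~\ref{prop:sparse}(ii), the conditional probability of a conflict, given the states so far, is at most
\begin{equation}\label{eq:conflict}
\frac2L\Big(k_u+\sum_{x\neq u}(k_x-1)\prob(x\sim u)\Big)=\frac2L\,\expec\Big[\sum_{x\sim u}k_x\Big]\leq\frac{2J}{L}\leq\frac1{50}.
\end{equation}
Each leaf therefore needs at most $50/49$ attempts on average. By Proposition~\ref{prop:sparse}(i), a run takes expected time $O(L)$ and aborts with probability $O(L^{-2})$. We repeat independent runs until one does not abort. Its output is uniform by~\eqref{eq:inv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
We may take $\gamma$ rational. Let $\beta=\gamma^4/2$, and take $\delta$ from Proposition~\ref{prop:dense}. We first find approximate weights. The exact weights lie in $[\gamma^2,\gamma^{-2}]$, because $w_i^2=(w_iw_j)(w_iw_l)/(w_jw_l)$. From $d_i-d_j=\sum_{l\neq i,j}(p_{il}-p_{jl})$ we get
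\begin{equation}
|\log w_i-\log w_j|\leq\frac{|d_i-d_j|}{\gamma(1-\gamma)(n-2)} .
\end{equation}
Split $[0,n]$ into a large constant number of equal intervals. Give all vertices whose degrees lie in the same interval a common weight, taken from a fine rational grid in $[\gamma^2,\gamma^{-2}]$. One of these boundedly many assignments satisfies $|d_i-\sum_jp_{ij}|\leq\delta n/2$ for all $i$, and we find it by trying them all. For these weights all $p_{ij}$ lie in $[\beta,1-\beta]$.

A run starts by including each edge $ij$ independently with probability $p_{ij}$. The probability of a graph is proportional to $\prod_iw_i^{k_i}$, so the graph is uniform given its degrees $\bfk$. We abort unless~\eqref{eq:tol} holds with $\delta/2$. By Hoeffding's inequality this abort has probability $o(1)$.

An \emph{elementary move} raises the degrees of two distinct vertices by one, or lowers both by one. We remove the discrepancy $\bfk-\bfd$ two units at a time. Two units of equal sign at different vertices take one move. Two units of opposite sign take two moves through a third vertex, and two units at the same vertex take three moves around a triangle. This requires $O(n^2)$ moves, and~\eqref{eq:tol} holds throughout.

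To raise the degrees of $u$ and $v$, we pin $uv$ at its current value. If that value is $0$, we change it to $1$ in both the graph and the pin, and update $\bfk$. These steps are exact, the second being a bijection. We clear the state, and repeat if the value was $1$. Lowering is symmetric. By Proposition~\ref{prop:dense}, a move needs at most $2/\beta$ attempts on average. A run thus takes expected time $O(n^2)$ and aborts with probability $o(1)$, and we conclude as before.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

In this section we reduce clearing to a statement about the number of switchings available in a graph.

\subsection{Tests}

A \emph{test} in a state $S$ is a randomized procedure with output $0$ or $1$. It knows $S$, and it examines $G\in\Omega(S)$ only through two kinds of query. It may ask whether a given pair is an edge, and it may ask for a uniformly chosen free edge at a given vertex $y$ with $r_y\geq1$. Each answer gives the value of one pair. The test has \emph{size} at most $q$ if its answers never involve more than $q$ distinct pairs.

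The \emph{transcript} $\omega$ of a test lists its random choices and the answers. Since $r_y$ is determined by $S$,
\begin{equation}\label{eq:transcript}
\prob(\text{the transcript is }\omega\mid G)=c_\omega\ind{G\text{ agrees with the answers in }\omega},
\end{equation}
where $c_\omega$ does not depend on $G$.

\subsection{Releasing one pin}\label{sec:release}

Let $uv$ be a pinned pair of $S$. For $s\in\{0,1\}$, let $S_s$ be the state $S$ with this pin set to $s$, and put $\Omega_s=\Omega(S_s)$. A \emph{switching scheme} for $uv$ with parameters $\eta\in(0,1)$ and $q$ consists of
\begin{itemize}
\item weights $K(G,G')=K(G',G)\geq0$ for $G\in\Omega_0$ and $G'\in\Omega_1$,
\item numbers $T_0,T_1>0$ that are determined by the state, and
\item tests $\mathcal T_s$ of size at most $q$ in the states $S_s$,
\end{itemize}
such that, for both values of $s$ and all $G\in\Omega_s$,
\begin{equation}\label{eq:scheme}
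f_s(G):=\sum_{G'\in\Omega_{1-s}}K(G,G')=T_s\big(1-\eta\,b_s(G)\big),\qquad b_s(G)=\prob(\mathcal T_s\text{ outputs }1\mid G).
\end{equation}
Summing over $G$ shows that, unless both sets are empty,
\begin{equation}\label{eq:ratio}
(1-\eta)\frac{T_0}{T_1}\leq\frac{|\Omega_1|}{|\Omega_0|}\leq\frac1{1-\eta}\,\frac{T_0}{T_1}.
\end{equation}
Given a scheme and a graph $G\in\Omega_s$, the step \textsc{Release} is as follows.
\begin{enumerate}[label=\arabic*.]
\item With probability $a=\dfrac{(1-\eta)T_{1-s}}{T_s+(1-\eta)T_{1-s}}$, delete the pin on $uv$ and stop.
\item With probability $\eta$, run $\mathcal T_s$. If it outputs $1$, pin its answers and stop.
\item Replace $G$ by $G'\in\Omega_{1-s}$, drawn with probability $K(G,G')/f_s(G)$, and set the pin on $uv$ to $1-s$.
\item With probability $1-\eta$, delete the pin on $uv$ and stop. Otherwise run $\mathcal T_{1-s}$. If it outputs $0$, pin its answers and stop. If it outputs $1$, discard its answers and repeat line~4.
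\end{enumerate}

\begin{lemma}\label{lem:release}
\textsc{Release} is exact. For every input graph, it deletes the pin on $uv$ and adds none with probability at least $1-2\eta$. Otherwise it adds at most $q$ pins.
\end{lemma}

\begin{proof}
Put unit mass on each graph in $\Omega_s$. Line~1 stops with mass $a$ on each of them. By~\eqref{eq:transcript}, line~2 stops with transcript $\omega$ with mass $(1-a)\eta c_\omega$ on each graph that agrees with $\omega$. The mass that reaches line~3 at $G$ is $(1-a)f_s(G)/T_s$. After line~3, the mass at $G'\in\Omega_{1-s}$ is therefore
\begin{equation}
(1-a)\frac{f_{1-s}(G')}{T_s}=(1-a)\frac{T_{1-s}}{T_s}\big(1-\eta\,b_{1-s}(G')\big).
\end{equation}
Line~4 is repeated with probability $\eta\,b_{1-s}(G')$, so the geometric series over its repetitions cancels the last factor. Line~4 thus stops with transcript $\omega$ with mass $(1-a)(T_{1-s}/T_s)\eta c_\omega$ on each graph that agrees with $\omega$. It deletes the pin with mass
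\begin{equation}
(1-a)\frac{T_{1-s}}{T_s}(1-\eta)=a
\end{equation}
on each $G'\in\Omega_{1-s}$.

Lines 1 and 4 together put mass $a$ on every graph of $\Omega_0\cup\Omega_1$, which is the set of graphs of the state without the pin. Every other outcome contributes a constant mass on the graphs of its final state. This proves~\eqref{eq:exact}. Finally, each of lines 2 and 4 ends by pinning answers with probability at most $\eta$.
\end{proof}

\subsection{Releasing all pins}

We say that a scheme is \emph{fast} if, for every graph, computing $T_0$ and $T_1$, running either test, and carrying out line~3 take expected time $O((1+|F|)^2)$. The same bound then holds for \textsc{Release}.

\begin{lemma}\label{lem:clear}
Fix $\eta$ and $q$ with $2\eta(q+1)<1$. Suppose that in every state $(\bfk,F)$ with $|F|\leq k_*$, each pin either has a fast scheme with these parameters, or is known to be redundant and can simply be deleted. Starting with at most two pins, release the lexicographically first pin until none is left, and abort if $|F|>k_*$. For every initial graph, the expected time and the expected number of steps are $O(1)$, and the probability of aborting is $O(e^{-ck_*})$ for some $c>0$.
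\end{lemma}

\begin{proof}
The function $\kappa(z)=(1-2\eta)z^{-1}+2\eta z^q$ satisfies $\kappa(1)=1$ and $\kappa'(1)<0$. Fix $z>1$ with $\kappa=\kappa(z)<1$. Let $F_t$ be the set of pins after $t$ steps. By Lemma~\ref{lem:release}, each step multiplies the conditional expectation of $z^{|F_t|}$ by at most $\kappa$. Summing over the times up to and including the stopping time gives $\expec\sum_tz^{|F_t|}\leq z^2/(1-\kappa)$. All three claims follow.
\end{proof}

\section{Switchings for heavy-tailed degrees}\label{sec:sparse}

We now construct a scheme with $\eta=1/15$ and $q=5$, for states with an intermediate degree sequence and $|F|\leq L^{1/3}$. Fix a pinned pair $uv$, and let $V_F\ni u,v$ be the set of endpoints of pins. If $u$ or $v$ has no free edge while the pin has value $0$, then $\Omega_1$ is empty and the pin is redundant. We exclude this case. Let $R_s=\sum_yr_y$ be the number of oriented free edges in state $S_s$, so that $R_s\geq L-2|F|$.

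\subsection{The switching}

A \emph{switching} of $G\in\Omega_s$ is a tuple of vertices $(x,a,b,y)$ such that
\begin{equation}\label{eq:five}
ux,\quad xa,\quad ab,\quad by,\quad yv
\end{equation}
are five distinct free pairs, with values $1,0,1,0,1$ if $s=0$ and with values $0,1,0,1,0$ if $s=1$. Flipping these five pairs and $uv$ preserves all degrees. It gives a graph $G'\in\Omega_{1-s}$, of which the same tuple is a switching. Let $K(G,G')$ be the number of switchings that turn $G$ into $G'$.

A \emph{candidate} is a tuple for which the pairs in~\eqref{eq:five} that should have value $1$ are free edges. The number of candidates is
\begin{equation}
T_0=r_ur_vR_0\qquad\text{or}\qquad T_1=R_1^2,
\end{equation}
where $r_u$ and $r_v$ refer to $S_0$. A candidate that is not a switching is \emph{bad}. For a vertex $z$, let $C(z)$ consist of $z$, the vertices of $V_F$, and the vertices joined to $z$ by a free edge.

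\begin{lemma}\label{lem:bad}
A bad candidate satisfies at least one of the following conditions:
\begin{align*}
s=0:&\qquad (1)\ a\in C(x),\qquad(2)\ b\in C(y);\\
s=1:&\qquad (1)\ x\in C(u),\qquad(2)\ y\in C(v),\qquad(3)\ b\in C(a).
\end{align*}
\end{lemma}

\begin{proof}
Suppose that none holds. Then the pairs that should have value $0$ are free non-edges, and it remains to check that pairs of equal value are distinct. We have $ux\neq yv$, since $uv$ is not free. If $xa=by$, then either $a=b$, or $a=y$ and $b=x$. The first is impossible, and the second makes $ab$ and $xa$ the same pair, although their values differ. Finally, $ab=ux$ forces $b=u$, or else $b=x$ and again $ab=xa$. Likewise $ab=yv$ forces $b=v$ or $b=y$. But $b\notin V_F$ and $b\neq y$.
\end{proof}

\subsection{A test that finds bad candidates}

Bad candidates are rare, whereas~\eqref{eq:scheme} asks for a test that finds them $1/\eta$ times as often as uniform sampling does. The next lemma provides this. It is the main place where the assumption on $J$ is used. Put $\Lambda=L/48$.

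\begin{lemma}\label{lem:near}
For each vertex $z$ there is a procedure that returns every oriented free edge $(z',z'')$ with $z'\in C(z)$ with probability exactly $1/\Lambda$, and otherwise returns nothing. It proposes at most one vertex $z'$, and its answers involve only the pairs $zz'$ and $z'z''$.
\end{lemma}

\begin{proof}
Let $H=\{1,\dots,\dmax\}$ and $U=H\cup V_F\cup\{z\}$. Every vertex outside $H$, including every leaf, has degree at most $\min(\dmax,J/\dmax)\leq\sqrt J$. Hence, for large $L$,
\begin{equation}
\sum_{z'\in H}d_{z'}+\sum_{z'\in U\setminus H}r_{z'}+J\leq2J+(2|F|+1)\sqrt J\leq\Lambda .
\end{equation}
We can therefore choose among the following mutually exclusive actions, and return nothing with the remaining probability.
\begin{enumerate}
\item For each $z'\in U$, with probability $r_{z'}/\Lambda$, propose $z'$. Keep it if $z'\in C(z)$.
\item With probability $J/\Lambda$, and provided that $r_z\geq1$, ask for a uniform free edge $zz'$ at $z$. If $z'\notin U$, keep $z'$ with probability $r_zr_{z'}/J$. This is at most one, since $r_z\leq\dmax$ and $r_{z'}\leq J/\dmax$.
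\end{enumerate}
Each $z'\in C(z)$ is kept with probability $r_{z'}/\Lambda$, and no other vertex is kept. If $z'$ is kept, return a uniform free edge at $z'$.
\end{proof}

Each condition in Lemma~\ref{lem:bad} has the form $z'\in C(z)$. Here $z'$ is an endpoint of one of the oriented edges of the candidate that range over all $R_s$ possibilities, and $z$ is determined by the rest of the candidate.

The test $\mathcal T_s$ continues with probability $3\Lambda/(\eta R_s)=15L/(16R_s)\leq1$, and then picks $j\in\{1,2,3\}$ uniformly. It draws the rest of the candidate uniformly, and then draws the oriented edge that occurs in condition $(j)$ by Lemma~\ref{lem:near}. It outputs $1$ if this produces a bad candidate for which $(j)$ is the first condition that holds. In all other cases, including $j=3$ when $s=0$, it outputs $0$.

A uniform oriented free edge is a query at a vertex $y$ chosen with probability $r_y/R_s$, so $\mathcal T_s$ is a test. Its answers involve only the pairs~\eqref{eq:five} of the possibly unfinished candidate, so it has size at most $5$. Each bad candidate leads to output $1$ with probability
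\begin{equation}
\frac{3\Lambda}{\eta R_s}\cdot\frac13\cdot\frac{R_s}{T_s}\cdot\frac1\Lambda=\frac1{\eta T_s}.
\end{equation}
The number of bad candidates thus equals $\eta T_sb_s(G)$, which is~\eqref{eq:scheme}.

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
We check that the scheme is fast. Store the half-edges in an array, grouped by their vertex in $\bfd$, with the groups in the order $1,\dots,n$ and the attached half-edges first in each group. Store their pairing by pointers, the edges in a hash table, and the pins in a list. This takes expected time $O(L)$ to set up, sorting of the degrees included, and expected time $O(1)$ to update when a leaf is returned or a switching is made.

Scanning the list gives $r_y$, and tells whether a pair is free. A uniform free edge at $y$ is found by drawing half-edges at $y$ until one is not pinned, which takes at most $1+|F|$ draws on average. A uniform oriented free edge is found in the same way. In Lemma~\ref{lem:near}, the first $J$ positions of the array select $z'\in H$ with probability $d_{z'}/\Lambda$, which we thin by the factor $r_{z'}/d_{z'}$. The vertices of $U\setminus H$ are handled by a scan. For line~3 of \textsc{Release} we draw candidates until one is a switching, which takes at most $1/(1-\eta)$ draws on average.

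Since $2\eta(q+1)=4/5$ and a switching replaces three edges, Lemma~\ref{lem:clear} with $k_*=L^{1/3}$ proves (i). For (ii), pin $uv$ and use~\eqref{eq:ratio}. For large $L$ it gives $|\Omega_1|/|\Omega_0|\leq\frac{15}{14}r_ur_vR_0/R_1^2\leq2r_ur_v/L$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coupling}}

We may assume that $L$ is large, since the claim is trivial for any finite set of sequences. Define $\CMnd$ by the initial matching of the first run. If that run does not abort, each pair of half-edges that is never switched is an edge both of the output and of the erased model. By Proposition~\ref{prop:sparse}(i), each conflict contributes $O(1)$ switched pairs on average. It also contributes $O(L\cdot L^{-3})$ edges on average through an abort. It therefore suffices to bound the expected number of conflicts.

Put $\mu_{ux}=d_ud_x/L$. Vertex $u$ has $d_u-1$ leaves, and $\prob(x\sim u)\leq\min(1,2\mu_{ux})$ for $x\in[n]$ at every attempt. By the left side of~\eqref{eq:conflict}, the expected number of conflicts is $O(\Xi)$, where
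\begin{equation}
\Xi=\sum_u\frac{d_u(d_u-1)}L+\sum_{u\neq x:\ d_u,d_x\geq2}\min(\mu_{ux},\mu_{ux}^2).
\end{equation}
We claim that $\Xi=O(\expec[Z])$. The expected number of self-loops at $u$ is $d_u(d_u-1)/(2L-2)$. Let $X$ be the number of edges between $u$ and $x$ in $\CMnd$, where $d_u,d_x\geq2$. Its factorial moments are
\begin{equation}
\expec[(X)_j]=\frac{(d_u)_j(d_x)_j}{(L-1)(L-3)\cdots(L-2j+1)}.
\end{equation}
If $\mu_{ux}\geq2$, then $\expec[(X-1)_+]\geq\expec[X]-1\geq\mu_{ux}/2$. If $\mu_{ux}<2$, then $\expec[(X)_2]\geq\mu_{ux}^2/4$, while $\expec[(X)_2^2]=\expec[(X)_4+4(X)_3+2(X)_2]=O(\mu_{ux}^2)$. The Cauchy--Schwarz inequality then bounds $\prob(X\geq2)$ from below by a constant times $\mu_{ux}^2$. This proves the claim.

For power-law degrees we have $L\geq n$ and $\prob(D_1D_2>t)=O(t^{1-\tau}\log t)$ for $t\geq2$. The second sum in $\Xi$ thus has mean $O(n^{3-\tau}\log n)$. The first is $O_\prob(n^{(3-\tau)/(\tau-1)})$, which is smaller. Since the erased model has at most as many edges as the uniform graph, the bound on the total difference follows. \qed

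\section{Switchings for dense degrees}\label{sec:dense}

In the dense case, the number of short switchings varies by a constant factor between graphs with the same degrees. We use long switchings instead, generated by a Markov chain that moves a unit of degree through the graph. We will see that the position of this unit becomes uniform in \emph{every} graph with the given degrees, and that the error can be measured by a test of small size.

Throughout this section we work under the assumptions of Proposition~\ref{prop:dense}, with $|F|\leq\sqrt n$. We fix a pinned pair $uv$, and let $V_F$ be the set of endpoints of pins. Put
\begin{equation}
\rho=\beta/8,\qquad\theta=1-\beta^2/32,\qquad B_{yz}=\ind{y\sim z}-p_{yz}.
\end{equation}
Then $B$ is symmetric, and $\beta\leq|B_{yz}|\leq1$ for all $y,z\in[n]$.

\subsection{A moving defect}\label{sec:defect}

Identify each graph with its set of free edges, and let $\boldsymbol r$ be the free degrees in $S_0$. For $y\in[n]$ and a sign $\sigma$, let $\mathcal W(y,\sigma)$ be the set of graphs on the free pairs with degrees $\boldsymbol r-\boldsymbol e_u+\sigma\boldsymbol e_y$. We call $(y,\sigma)$ the \emph{defect}. Then $\Omega_0=\mathcal W(u,+)$ and $\Omega_1=\mathcal W(v,-)$.

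From a graph in $\mathcal W(y,\sigma)$, the chain proposes a uniform vertex $z\in[n]$. If $yz$ is free, it flips this pair with probability $\rho(\sigma B_{yz})_+$, which moves the defect to $(z,-\sigma)$. Thus an edge is removed with probability $\rho(1-p_{yz})$ when $\sigma=+$, and added with probability $\rho p_{yz}$ when $\sigma=-$. By~\eqref{eq:pij}, the chain is reversible for the measure that gives weight $w_y^{\sigma}$ to each graph in $\mathcal W(y,\sigma)$, where we read $\sigma$ as $\pm1$.

Let $W_\ell$ be its $\ell$-step transition matrix, for a constant $\ell$ chosen below. For $G\in\Omega_0$ and $G'\in\Omega_1$, put
\begin{equation}
K(G,G')=2n\,w_uW_\ell(G,G')=2n\,w_v^{-1}W_\ell(G',G).
\end{equation}
Then $f_0=w_ug_0$ and $f_1=g_1/w_v$, where $g_s(G)=2nW_\ell(G,\Omega_{1-s})$.

Let $\xi$ and $\xi'$ be the defects of $\Omega_s$ and $\Omega_{1-s}$, and let $y'\in\{u,v\}$ be the vertex of $\xi'$. Write $z_t$ for the proposal at time $t$. If the defect ends at $\xi'$, then the last flip was made with proposal $y'$. Hence
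\begin{equation}\label{eq:last}
g_s(G)=2\sum_{t=1}^\ell\prob\big(\text{the last flip is at time }t\text{ and the defect ends at }\xi'\mid z_t=y'\big).
\end{equation}

\subsection{Estimators}

For a real function $f$ on $\Omega_s$, we write $\|f\|_q\leq\zeta$ if some randomized procedure asks for the values of at most $q$ pairs and returns a number $Y$ with $|Y|\leq\zeta$ and $\expec[Y\mid G]=f(G)$. We will use three rules.

First, $\|f+g\|_q\leq\|f\|_q+\|g\|_q$: run one of the two procedures, with probabilities proportional to their bounds, and rescale. Second, $\|fg\|_{q+q'}\leq\|f\|_q\|g\|_{q'}$: run both independently. Third, a common bound for a family of functions holds for their average: choose a random member. All procedures below are explicit and use these rules a bounded number of times.

Our goal is to show that $\|g_s-1\|_q$ is much smaller than $1/q$. It is not enough that $g_s-1$ is small, since we also need an estimator that is small on \emph{every} outcome.

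For a probability measure $\nu$ on $[n]$, equip $\mathcal X=[n]\times\{+,-\}$ with the product $\bar\nu$ of $\nu$ and the uniform measure on the signs. We describe an operator by a \emph{diagonal} $a$ and a \emph{kernel} $b$. It maps $g$ to $a(\xi)g(\xi)+\int b(\xi,\xi')g(\xi')\,d\bar\nu(\xi')$. A product of two operators has diagonal $a_1a_2$ and kernel
\begin{equation}\label{eq:product}
a_1(\xi)b_2(\xi,\xi')+b_1(\xi,\xi')a_2(\xi')+\int b_1(\xi,\xi'')b_2(\xi'',\xi')\,d\bar\nu(\xi'').
\end{equation}
These formulas make sense at all points of $\mathcal X$, also outside the support of $\bar\nu$. When $\nu$ is uniform, we define the $q$-norm of an operator as $\max_\xi\|a(\xi)\|_q+\max_{\xi,\xi'}\|b(\xi,\xi')\|_q$. By~\eqref{eq:product}, the rules for sums and products also hold for operators.

\subsection{Contraction}

Let $\Pi$ be the operator with diagonal $0$ and kernel $1$, the projection on the constants. Define a diagonal $\sD$ and a kernel $\sQ$ by
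\begin{equation}
\sD(y,\sigma)=1-\frac\rho2\int|B_{yz}|\,d\nu(z),\qquad\sQ\big((y,\sigma),(z,\sigma')\big)=2\rho(\sigma B_{yz})_+\ind{\sigma'=-\sigma},
\end{equation}
and put $\sR=(I-\Pi)(\sD+\sQ)(I-\Pi)$. With $e_y=\int B_{yz}\,d\nu(z)$, the identity $t_+-|t|/2=t/2$ shows that $\sR$ has diagonal $\sD$ and kernel
\begin{equation}\label{eq:Rkernel}
\tilde\sQ\big((y,\sigma),(z,\sigma')\big)=\sQ\big((y,\sigma),(z,\sigma')\big)-1-\frac{\rho\sigma}2e_y+\frac{\rho\sigma'}2e_z .
\end{equation}
In particular $|\tilde\sQ|\leq2$ and $0\leq\sD\leq1-\beta^2/16\leq\theta$. The next lemma makes no assumption on the degrees.

\begin{lemma}\label{lem:contract}
For every graph, every $\nu$ and every $j\geq2$, the kernel of $\sR^j$ is at most $6j^2\theta^{j-2}$ in absolute value at all points.
\end{lemma}

\begin{proof}
Put $\mathsf A=\sD+\sQ-I$, and let $g\in L^2(\bar\nu)$ have mean zero. Since $B$ is symmetric,
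\begin{equation}
\langle g,\mathsf Ag\rangle=-\frac\rho4\iint|B_{yz}|\big(g(y,+)-g(z,-)\big)^2d\nu(y)\,d\nu(z)\leq-\frac{\rho\beta}2\|g\|_{L^2}^2 .
\end{equation}
The inequality uses $|B_{yz}|\geq\beta$, and that the means of $g(\cdot,+)$ and $g(\cdot,-)$ have a nonpositive product. The operator norm of $\mathsf A$ is at most $2\rho$. Therefore
\begin{equation}
\|g+\mathsf Ag\|_{L^2}^2\leq(1-\rho\beta+4\rho^2)\|g\|_{L^2}^2\leq\theta^2\|g\|_{L^2}^2,
\end{equation}
so $\sR$ has operator norm at most $\theta$. Splitting at the first and the last factor $\tilde\sQ$ gives
\begin{equation}
\sR^j=\sD^j+\sum_{i+i'=j-1}\sD^i\tilde\sQ\sD^{i'}+\sum_{i+i'+i''=j-2}\sD^i\tilde\sQ\sR^{i''}\tilde\sQ\sD^{i'} .
\end{equation}
By the Cauchy--Schwarz inequality, the kernel of $\tilde\sQ\sR^{i''}\tilde\sQ$ is bounded by $4\theta^{i''}$. The kernel of $\sR^j$ is thus bounded by $2j\theta^{j-1}+4j^2\theta^{j-2}$.
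\end{proof}

\begin{lemma}\label{lem:ustat}
Let $\nu$ be uniform. There are $\ell_0$ and $q_0$, depending only on $\beta$, such that $\|\sR^{\ell_0}\|_{q_0}\leq1/2$.
\end{lemma}

\begin{proof}
Choose $\ell_0\geq2$ with $6\ell_0^2\theta^{\ell_0-2}\leq1/8$. The estimator $1-\frac\rho2|B_{yz}|$, with $z$ uniform, shows that $\|\sD\|_1\leq\theta$. The diagonal of $\sR^{\ell_0}$ therefore has $\ell_0$-norm at most $\theta^{\ell_0}\leq1/8$.

Fix two points of $\mathcal X$. By~\eqref{eq:product} and~\eqref{eq:Rkernel}, the kernel of $\sR^{\ell_0}$ at these points equals $\int\Phi\,d\nu^{\otimes j}$ for every $\nu$. Here $\Phi$ does not depend on $\nu$, and $\Phi(z_1,\dots,z_j)$ depends only on the entries of $B$ among $z_1,\dots,z_j$ and the two fixed vertices. Both $j$ and $\max|\Phi|$ are bounded in terms of $\ell_0$.

Draw $N$ independent uniform vertices $Z_1,\dots,Z_N$, and let $Y$ be the average of $\Phi(Z_{i_1},\dots,Z_{i_j})$ over all tuples of distinct indices. Then $Y$ is unbiased for the kernel with uniform $\nu$, and it reads at most $(N+2)^2$ pairs. The average over \emph{all} tuples of indices differs from $Y$ by at most $j^2\max|\Phi|/N$. That average is the kernel for the empirical measure of $Z_1,\dots,Z_N$, so it is at most $1/8$ in absolute value by Lemma~\ref{lem:contract}. For a large constant $N$ we get $|Y|\leq1/4$ on every outcome.
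\end{proof}

\begin{lemma}\label{lem:g}
There are $\ell$, $q$, $\delta$ and a rational $\zeta>0$, depending only on $\beta$, such that $\zeta(q+1)\leq1/5$ and $\|g_s-1\|_q\leq\zeta$ for both values of $s$ and all large $n$.
\end{lemma}

\begin{proof}
Let $\nu$ be uniform, $\ell=m\ell_0$ and $q=m\max(q_0,2\ell_0)$, with $m$ chosen below. The \emph{frozen chain} on $\mathcal X$ proposes a uniform vertex $z$, and moves from $(y,\sigma)$ to $(z,-\sigma)$ with probability $\rho(\sigma B_{yz})_+$. It reads $B$ from the initial graph $G$, including its pinned pairs, and never changes $G$. Its transition operator is $\sP=\sH+\sQ$, with diagonal $\sH(y,\sigma)=\sD(y,\sigma)-\frac{\rho\sigma}2e_y$.

\smallskip\noindent\emph{Mixing of the frozen chain.}
The numbers $e_y=(k_y-\sum_zp_{yz})/n$ are determined by the state, and $|e_y|\leq\delta$ by~\eqref{eq:tol}. By~\eqref{eq:Rkernel} we have $\sP=\Pi+\sR+\sE$, where $\sE$ does not depend on $G$ and $\|\sE\|_0\leq\delta$. Also $\|\Pi\|_0\leq1$, $\|\sR\|_1\leq3$ and $\Pi\sR=\sR\Pi=0$. In the expansion of $\sP^\ell$, the terms without $\sE$ sum to $\Pi+\sR^\ell$. By Lemma~\ref{lem:ustat},
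\begin{equation}\label{eq:mix}
\|\sP^\ell-\Pi\|_q\leq2^{-m}+(4+\delta)^\ell-4^\ell\leq2^{-m}+\ell5^\ell\delta .
\end{equation}
The kernel of $\sP^\ell$ at $(\xi,\xi')$ is $2n$ times the probability that the frozen chain goes from $\xi$ to $\xi'$ in $\ell$ steps. Let $\bar g(G)$ be the contribution of the trajectories that move at least twice. The remainder is the kernel of $\sum_{t=1}^\ell\sH^{t-1}\sQ\sH^{\ell-t}$. For $\delta\leq\beta^2/32$ we have $\|\sH\|_1\leq\theta$, so the remainder has $q$-norm at most $\ell\theta^{\ell-1}$. With~\eqref{eq:mix} this gives
\begin{equation}\label{eq:gbar}
\|\bar g-1\|_q\leq2^{-m}+\ell\theta^{\ell-1}+\ell5^\ell\delta .
\end{equation}

\noindent\emph{Comparison with the true chain.}
Decompose $\bar g$ by the time $t$ of the last move, as in~\eqref{eq:last}. Run both chains with the same proposals and coins, with $z_t=y'$. Call the proposals \emph{good} if the $z_j$ with $j\neq t$ are distinct and lie outside $V_F$.

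Suppose that they are good. If there is no move before time $t$, then neither event occurs: the true chain cannot flip the pinned pair $uv$, and $\bar g$ requires two moves. Otherwise every pair that is inspected is free and is inspected only once, so the two defects follow the same path. The two events therefore coincide for good proposals.

The proposals fail to be good with a known probability, which does not depend on $G$ and is at most $\ell(\ell+|V_F|)/n$. We can draw them conditionally on this event, by first drawing the first offending index, and then simulate both chains. This reads at most $2\ell$ pairs. Hence
\begin{equation}\label{eq:freeze}
\|g_s-\bar g\|_q\leq2\ell^2(\ell+|V_F|)/n=o(1).
\end{equation}
Finally, $q$ grows linearly in $m$, while the first two terms of~\eqref{eq:gbar} decay exponentially. We choose first $m$, then $\delta$, and then $n$ so that the sum of~\eqref{eq:gbar} and~\eqref{eq:freeze} is at most $\zeta=1/(5(q+1))$.
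\end{proof}

\subsection{Proof of Proposition~\ref{prop:dense}}

Let $Y$ be the estimator of $g_s-1$ from Lemma~\ref{lem:g}. The test $\mathcal T_s$ computes $Y$, and outputs $1$ with probability $(\zeta-Y)/(2\zeta)$. Then $g_s=(1+\zeta)(1-\eta b_s)$ with $\eta=2\zeta/(1+\zeta)$. So~\eqref{eq:scheme} holds with $T_0=(1+\zeta)w_u$ and $T_1=(1+\zeta)/w_v$, and $2\eta(q+1)\leq4/5$.

The scheme is fast. We store the adjacency matrix and the list of pins. The weights take boundedly many values, so the sums $\sum_zp_{yz}$ can be tabulated in advance, and all probabilities are ratios of integers of $O(1)$ words. For line~3 of \textsc{Release}, pick $t\in[\ell]$ uniformly and run the chain of Section~\ref{sec:defect} with $z_t=y'$. Accept if the event in~\eqref{eq:last} occurs, and otherwise undo the flips and try again. The accepted graph has law proportional to $W_\ell(G,\cdot)$ on $\Omega_{1-s}$, as required. Each trial succeeds with probability $g_s(G)/(2\ell)\geq(1-\zeta)/(2\ell)$.

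Lemma~\ref{lem:clear} with $k_*=\sqrt n$ now proves (i). Since $T_0/T_1=p_{uv}/(1-p_{uv})$ and $\eta<1/4$, part (ii) follows from~\eqref{eq:ratio}. \qed

\end{document}
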